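# Incidence bounds in all dimensions over arbitrary fields, and the Erdős–Falconer conjecture in even dimensions over prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fox–Pach–Sheffer–Suk–Zahl incidence bound for algebraic relations in all dimensions and over every field, with no ε-loss. In characteristic $p$ we require one of the two sets to have at most $p$ elements. We also prove the Guth–Katz point–line bound with sharp dependence on the characteristic, and deduce the Erdős–Falconer distance conjecture over prime fields in all even dimensions. Finally, we improve Rudnev's point–plane bound for unbalanced configurations.

## 1. Introduction

Throughout, $\mathbb F$ is a field of characteristic $p$, with $p=\infty$ in characteristic zero.

Rudnev [Ru] proved that $m$ points and $n\ge m$ planes in $\mathbb F^3$, with at most $s$ collinear points and $m=O(p^2)$, have $O(m^{1/2}n+sn)$ incidences. In his short proof of this theorem, de Zeeuw [dZ] points to two real results not then known over other fields: the stronger point–plane bounds for small $s$, and the Guth–Katz point–line bound [GK]. Their proofs, like those of most real incidence theorems, cut space into cells.

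Recently Lewko [Le] and, independently, Miao and Xie [MX] proved that $m$ points and $n$ lines in $\mathbb F^2$ have
$$O\big((mn)^{2/3}+m+n+mn/p\big)\tag{1.1}$$
incidences. Our first theorem treats every algebraic relation in every dimension.

**Theorem 1.** *Let $a,b,s\ge2$. Let $P\subset\mathbb F^a$ and $Q\subset\mathbb F^b$ have sizes $m$ and $n$, with $\min(m,n)\le p$. For a polynomial $f$, let $G$ be the bipartite graph $\{(x,y)\in P\times Q:f(x,y)=0\}$. The number of edges of $G$ lying in no copy of $K_{s,s}$ is*
$$O_{a,b,s,\deg f}\Big(m^{\frac{ab-b}{ab-1}}\,n^{\frac{ab-a}{ab-1}}+m+n\Big).$$

In particular, this bounds all edges when $G$ is $K_{s,s}$-free. A system of equations reduces to one equation by taking a generic linear combination.

Over $\mathbb R$, the bound for $K_{s,s}$-free graphs is due to Fox, Pach, Sheffer, Suk and Zahl [FPSSZ], with an ε-loss removed by Tidor and Yu [TY]. Over general fields, the case $a=b=2$ was proved, in a larger range of sizes, by Le Quang-Ham [LQ]. For $a=b\ge3$ and $m=n$, the best general bound was $O(n^{2-1/a})$, due to Milojević, Sudakov and Tomon [MST]. Theorem 1 gives $O(n^{2-2/(a+1)})$. To our knowledge this is new even over $\mathbb C$.

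The Erdős–Falconer problem was introduced by Iosevich and Rudnev [IR]. Over prime fields and in even dimension $2\nu$, the conjecture is that $p^{\nu+\varepsilon}$ points determine a positive proportion of all distances. We prove it.

**Theorem 2.** *Let $p$ be an odd prime, $q$ a nondegenerate quadratic form on $\mathbb F_p^{2\nu}$, and $E\subset\mathbb F_p^{2\nu}$. If $|E|\ge p^\nu(\log p)^2$, then*
$$|\{q(x-y):x,y\in E\}|\ge cp,$$
*where $c>0$ is absolute. If $q$ has Witt index $\nu-1$, then $|E|\ge p^\nu\log p$ suffices.*

The best previous thresholds for a positive proportion were $p^{5/4}$ in the plane [MPPRS] and $p^{\nu+1/4}$ in general (Pham, Shen and Xue; see [PSTX, §1]). Near the conjectured threshold, Pham, Shen, Tran and Xue [PSTX] obtained $\Omega(p/\log p)$ distances. They did so by proving the next theorem for $n<p^2/6$. We need it for larger $n$.

**Theorem 3.** *Consider $m$ points and at most $n$ lines in $\mathbb F^3$, with at most $\sqrt n$ of the lines in any plane. The number of incidences is*
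$$O\big(m^{1/2}n^{3/4}+m+n+mn/p^2\big).$$

The points and lines of $\mathbb F_p^3$ show that the last term is necessary.

**Theorem 4.** *Consider $m$ points and $n\ge m$ planes in $\mathbb F^3$, with at most $s$ of the points on any line. The number of incidences is*
$$O\big((mn)^{3/4}\sqrt{\log 2n}+sn+mn/p\big).$$

Apart from the logarithm and the necessary last term, this is the real bound of Elekes and Tóth [ET]. We do not claim that the logarithms in Theorems 2 and 4, or the size restriction in Theorem 1, are optimal.

**Sources of the method.** Lifting a configuration, bounding two degrees separately, and differentiating along the lifts come from [Le, MX]. Passing to a component that survives many differentiations is the device of Philippon's zero estimates [Ph] and Faltings' product theorem [Fa]. Our use of Hilbert functions and finite-degree closures is in the spirit of [CP, NW, Wa]. The reduction of Theorem 2 to Theorem 3 follows [ES, GK, PSTX].

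## 2. Volumes and Hilbert functions

We work over an algebraically closed field $K\supset\mathbb F$. Varieties are irreducible, and $U\lesssim V$ means $U=O(V)$.

Split the coordinates of $K^N$ into two groups, the second possibly empty. For integers $d,e\ge1$, let $R=R(d,e)$ be the space of polynomials of degree at most $d$ in the first group and at most $e$ in the second. Put $R^t=R(td,te)$. This space is spanned by $t$-fold products of elements of $R$.

A basis of $R$ embeds $K^N$ in a projective space. The *volume* $\operatorname{vol}Z$ of a variety $Z$ is the degree of the closure of its image. For an ideal $J$, let $h_J(t)$ be the dimension of $R^t$ modulo $J$. For a set $Z$, put $h_Z=h_{I(Z)}$.

We use four standard facts, in which $z=\dim Z$.

**(V1)** (Bézout.) If $g_1^\mu,\dots,g_r^\mu\in R^t$, the components of $Z\cap\{g_1=\dots=g_r=0\}$ of codimension $r$ in $Z$ have total volume at most $(t/\mu)^r\operatorname{vol}Z$. For $r=1$ this holds because each component has multiplicity at least $\mu$ in the divisor of $g_1^\mu$; then iterate. Also, the components of the intersection of $Z$ with the zero set of any subset of $R$ have total volume at most $\operatorname{vol}Z$.

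**(V2)** (Chardin [Ch].) $h_Z(t)\le\binom{t+z}{z}\operatorname{vol}Z$.

**(V3)** If $g_1,\dots,g_z\in R$ are algebraically independent on $Z$, then $[K(Z):K(g_1,\dots,g_z)]\le\operatorname{vol}Z$. Equality holds for generic $g_i$.

**(V4)** $h_J(\lambda t)\le(2\lambda)^Nh_J(t)$ for positive integers $\lambda,t$.

To see (V4), give the two groups of variables weights $1/d$ and $1/e$, and use a monomial order refining the weight. The map $\gamma\mapsto\lfloor\gamma/2\lambda\rfloor$ on exponents sends standard monomials of weight at most $2\lambda t$ to standard monomials of weight at most $t$. It is at most $(2\lambda)^N$-to-one.

For a component $Z$ of $V(J)$, let $m_Z(J)$ be the length of $\mathcal O_{K^N,Z}/J$.

**Lemma 2.1.** *Let $J_0\subset J$ be ideals, with $J_0$ generated by elements of $R^{t_0}$. Let $Z_1,Z_2,\dots$ be distinct $z$-dimensional components of both $V(J_0)$ and $V(J)$. For $t\ge Nt_0$,*
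$$h_J(t)\ge\binom{t-Nt_0+z}{z}\sum_i m_{Z_i}(J)\operatorname{vol}Z_i.$$

*Proof.* Choose generic $f_1,\dots,f_{N-z}\in J_0\cap R^{t_0}$ and $g_1,\dots,g_z\in R$. Over $K'=K(T_1,\dots,T_z)$, let $F_1,\dots,F_N$ be the polynomials $f_i$ and $g_i-T_i$. The generic points of the $Z_i$ give isolated zeros of this system. Let $\mathcal A$ be the product of the local rings of the system at these zeros.

We claim that $R^{Nt_0}$ spans $\mathcal A$ over $K'$. This is the Bézoutian argument of [SS]. Write
$$F_i(x)-F_i(x')=\sum_j a_{ij}(x,x')(x_j-x_j'),$$
with $a_{ij}\in R^{t_0}$ as polynomials in $x$, and put $\Theta=\det(a_{ij})\in\mathcal A\otimes\mathcal A$. By Cramer's rule, $(x_j-x'_j)\Theta=0$. Hence $\phi\mapsto(1\otimes\phi)\Theta$ is an $\mathcal A$-linear map $\mathcal A^*\to\mathcal A$. Its image lies in the span of $R^{Nt_0}$.

Extend scalars to $\overline{K'}$. A nonzero kernel would contain a simple submodule, hence the evaluation at some zero $\xi$. But $\Theta(x,\xi)$ generates the socle of the local complete intersection at $\xi$ [BH, §2.3], so it is nonzero. The map is therefore bijective, which proves the claim.

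By (V3), $\mathcal A/J\mathcal A$ has dimension $\sum m_{Z_i}(J)\operatorname{vol}Z_i$ over $K'$. Choose a basis in $R^{Nt_0}$ and multiply it by the monomials of degree at most $t-Nt_0$ in the $g_i$. The products are $K$-independent modulo $J$. ∎

Together with (V4), the lemma shows that if $J$ is generated in $R^t$, then
$$\sum_{Z\text{ component of }V(J)}m_Z(J)\,t^{\dim Z}\operatorname{vol}Z\lesssim h_J(t).\tag{2.1}$$

For a finite set $T\subset K^a$, let $h(T,k)$ be the dimension of the space of restrictions to $T$ of polynomials of degree at most $k$. Call $T$ *$k$-independent* if $h(T,k)=|T|$. Let $\operatorname{cl}_kT$ be the common zero set of the polynomials of degree at most $k$ vanishing on $T$. Write $\operatorname{vol}_kC=k^{\dim C}\deg C$. For $1\le k'\le k$, the preceding results give the following.

**(T1)** The isolated points of $\operatorname{cl}_kT$ are $ak$-independent. Any set $T'$ of them satisfies $|T'|\lesssim(k/k')^ah(T',k')$.

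**(T2)** The components $C$ of $\operatorname{cl}_kT$ satisfy $\sum\operatorname{vol}_kC\lesssim h(T,k)$. Hence the set $T''$ of points of $T$ not isolated in $\operatorname{cl}_kT$ satisfies $h(T'',k')\lesssim(k'/k)|T|$.

## 3. Proof of Theorem 1

Constants in this section depend on $a,b,s,\deg f$. The variables of $f$ are $X=(X_1,\dots,X_a)$ and $Y=(Y_1,\dots,Y_b)$.

### 3.1. Preparation

Call an edge *free* if it lies in no $K_{s,s}$. By symmetry assume $m\le p$. We may assume $p>\deg f$, since otherwise $m=O(1)$. Delete the vertices for which $f(x,\cdot)$ or $f(\cdot,y)$ is the zero polynomial. They carry $O(m+n)$ free edges.

For a set $\Gamma_0$ containing a positive proportion of the remaining free edges, $f(\cdot,y)$ has the same order of vanishing $o$ at $x$. Replace $f$ by a generic linear combination of its $X$-derivatives of order less than $o$. The new graph is a subgraph of $G$ containing $\Gamma_0$, and the polynomials $f(x,\cdot)$ and $f(\cdot,y)$ remain nonzero. After a linear change of coordinates, $\partial_af:=\partial f/\partial X_a$ is nonzero at every point of $\Gamma_0$. It suffices to bound $|\Gamma_0|$.

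For $\Gamma\subset\Gamma_0$, write $\Gamma_y\subset P$ and $\Gamma^x\subset Q$ for the neighbourhoods of $y$ and $x$, and put
$$\alpha_k(\Gamma)=\sum_yh(\Gamma_y,k),\qquad\beta_e(\Gamma)=\sum_xh(\Gamma^x,e).$$

**Lemma 3.1.** *Assign to each endpoint $x\in P$ of $\Gamma$ a positive-dimensional variety $C(x)\ni x$. Suppose the distinct varieties used satisfy $\sum\operatorname{vol}_kC\le v$. Call $(x,y)$* rare *if $f(\cdot,y)$ vanishes on $C(x)$ and fewer than $s$ elements of $Q$ have this property. Then the set $\Gamma'$ of nonrare edges of $\Gamma$ satisfies $\alpha_k(\Gamma')\lesssim nv/k$. The same holds with the two sides exchanged.*

*Proof.* Fix $y$ and $C$. If $f(\cdot,y)$ does not vanish on $C$, its zeros on $C$ contribute $O(\operatorname{vol}_kC/k)$ to $h(\Gamma'_y,k)$, by Bézout and (V2). Suppose it vanishes on $C$ and there is a nonrare edge $(x,y)$ with $C(x)=C$. Since this edge is free, $|P\cap C|<s\lesssim\operatorname{vol}_kC/k$. Now sum over $C$ and $y$. ∎

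### 3.2. The main estimate

**Proposition 3.2.** *Let $\Gamma\subset\Gamma_0$, and let $k,e,\mu$ be positive integers with $\mu\le e$ and $\mu\le cp$, for a small constant $c$. Put $\beta=\beta_e(\Gamma)$. There is a partition $\Gamma=\Gamma_1\cup\dots\cup\Gamma_4$ such that:*

1. *the endpoints $y$ of $\Gamma_1$ are covered by positive-dimensional varieties $S\subset K^b$ with $\sum\operatorname{vol}_eS\lesssim\beta\mu/p$;*
2. *$\alpha_k(\Gamma_2)\lesssim\beta$;*
3. *$|\Gamma_3|\lesssim\alpha_k(\Gamma)$;*
4. *$\sum_{x\in P_0}h(\Gamma_4^x,e)\lesssim\beta/\mu$ for every $ak$-independent set $P_0\subset P$.*

*Proof.* Use $R=R(k\mu,e)$ on $K^a\times K^b$. Let $W=\{f=0,\ \partial_af\ne0\}$. Its fibres $W_y$ over $K^b$, called *leaves*, are smooth of dimension $a-1$. Let $\operatorname{ord}_wF$ be the order of vanishing at $w$ of $F$ restricted to the leaf through $w$.

The derivations
$$D_i=(\partial_af)\partial_i-(\partial_if)\partial_a\qquad(1\le i<a)$$
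span the tangent spaces of the leaves and raise degrees by $O(1)$. For $l\le p$, we have $\operatorname{ord}_wF\ge l$ if and only if $D^\gamma F(w)=0$ for all $|\gamma|<l$.

**Step 1: two spaces of polynomials.** Put $t=\deg f$ and $L=t+2a+b+1$. Define
$$\mathcal F=\{F\in R^t:\operatorname{ord}_wF\ge L\mu\text{ for all }w\in\Gamma\}.$$
Define $\mathcal F_y\supset\mathcal F$ in the same way, using only the edges at $y$. We claim that their codimensions in $R^t$ satisfy
$$\operatorname{codim}\mathcal F\lesssim\mu^{a-1}\beta,\qquad\operatorname{codim}\mathcal F_y\lesssim\mu^{a-1}h(\Gamma_y,k).\tag{3.1}$$

For the first bound, fix $x$ and one of the $O(\mu^{a-1})$ indices $|\gamma|<L\mu$. The polynomial $D^\gamma F(x,\cdot)$ has degree $O(e)$. By (V4), its vanishing on $\Gamma^x$ imposes $O(h(\Gamma^x,e))$ conditions.

For the second bound, it suffices that $F(\cdot,y)$ lie in $I(\Gamma_y)^{L\mu}+(f(\cdot,y))$. Use a graded monomial order, and let $X^\gamma$ be a standard monomial for this ideal of degree at most $tk\mu$. Then $X^{\lfloor\gamma/L\mu\rfloor}$ is standard for $I(\Gamma_y)$ and has degree at most $k$. Moreover some $\gamma_i<t$, because the leading monomial of $f(\cdot,y)$ does not divide $X^\gamma$. There are $O(\mu^{a-1}h(\Gamma_y,k))$ such $\gamma$.

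**Step 2: stable components.** Let $\mathcal G$ be $\mathcal F$ or some $\mathcal F_y$. For $1\le i\le L$, let $J_i$ be generated by the $D^\gamma F$ with $F\in\mathcal G$ and $|\gamma|<i\mu$. This ideal contains $f$ and is generated in $R^{O(1)}$. Put
$$\Sigma_i(\mathcal G)=V(J_i)\cap W=\{w\in W:\operatorname{ord}_wF\ge i\mu\text{ for all }F\in\mathcal G\}.$$
Call $Z$ *stable* if it is the closure of a common component of $\Sigma_i(\mathcal G)$ and $\Sigma_{i+1}(\mathcal G)$ for some $i$. Let $j'(Z)$ be the dimension of $T_wZ\cap T_wW_y$ at a general point $w=(x,y)$ of $Z$.

We claim that $m_Z(J_i)\gtrsim\mu^{a-1-j'(Z)}$. At a general $w$, the variety $Z$ is smooth and $\mathcal O_w/J_i$ is Cohen–Macaulay. So $m_Z(J_i)$ is the colength of $J_i$ on any smooth slice through $w$ that is transversal to $Z$ and of complementary dimension. Choose the slice to contain a smooth germ in $W_y$ of dimension $a-1-j'(Z)$. Since $w\in\Sigma_{i+1}(\mathcal G)$, all elements of $J_i$ vanish to order at least $\mu$ on this germ. The claim follows.

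Since $\mathcal G\subset J_i$, we obtain from (2.1) and (V4) that
$$\sum_{Z\text{ stable for }\mathcal G}\mu^{-j'(Z)}\operatorname{vol}Z\lesssim\mu^{1-a}\operatorname{codim}\mathcal G.\tag{3.2}$$

**Step 3: assigning edges.** An edge $w=(x,y)$ lies in $\Sigma_L(\mathcal F_y)$. Choose nested components containing $w$ of
$$\Sigma_L(\mathcal F_y)\subset\dots\subset\Sigma_{L-a}(\mathcal F_y).$$
These sets lie in $W_y$, because $Y_i-y_i\in\mathcal F_y$. So two consecutive components agree, and we obtain a stable variety $V\ni w$. We have $j'(V)=\dim V$ and $\operatorname{vol}V\ge\mu^{\dim V}$. By (3.1) and (3.2), there are $O(\alpha_k(\Gamma))$ varieties $V$ altogether.

Each $V\cap W$ lies in $\Sigma_{L-a}(\mathcal F)$. The same chain argument gives a variety $Z\supset V$ that is stable for $\mathcal F$. Fix one such $Z$ for each $V$, and assign $w$ to $V$ and to $Z$. The distinct varieties $Z$ satisfy
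$$\sum_Z\mu^{-j'(Z)}\operatorname{vol}Z\lesssim\beta.\tag{3.3}$$

Let $S$ be the closure of the projection of $Z$ to $K^b$, and put $j=\dim Z-\dim S$. Then $j'=\dim\Omega_{K(Z)/K(S)}\ge j$. We place an edge $(x,y)$ assigned to $Z$ in the first applicable class:

- $\Gamma_1$, if $j'>j$;
- $\Gamma_2$, if $|Q\cap S|<s$;
- $\Gamma_3$, if $f(x,\cdot)$ vanishes on $S$;
- $\Gamma_4$, otherwise.

**Step 4: the four estimates.**

(1) Here $K(Z)/K(S)$ is inseparable, so $p<\infty$ and $\dim S>0$. Choose coordinates $u_1,\dots,u_j$ among the $X_i$ that form a transcendence basis over $K(S)$. The finite extension $K(Z)/K(S)(u)$ has a module of differentials of dimension at least $j'-j$. Its degree is therefore at least $p^{j'-j}$.

Apply (V3) to $u_1^\mu,\dots,u_j^\mu$ and $\dim S$ generic polynomials of degree $e$ in $Y$. This gives $\operatorname{vol}Z\ge p^{j'-j}\mu^j\operatorname{vol}_eS$. Hence $\mu^{-j'}\operatorname{vol}Z\ge(p/\mu)\operatorname{vol}_eS$, and (3.3) proves (1).

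In the remaining cases $j'=j$.

(2) For each of the fewer than $s$ points $y\in Q\cap S$, the components of $Z\cap\{Y=y\}$ have dimension at least $j$ and total volume at most $\operatorname{vol}Z$. Such a component $C\times\{y\}$ has volume $\mu^{\dim C}\operatorname{vol}_kC$. By (V2), the edges assigned to $Z$ contribute $O(\mu^{-j}\operatorname{vol}Z)$ to $\alpha_k(\Gamma_2)$. Apply (3.3).

(3) Here $|Q\cap S|\ge s$. If a free edge of this type exists, fewer than $s$ points $x'\in P$ have $f(x',\cdot)$ vanishing on $S$. Thus fewer than $s$ edges of $\Gamma_3$ are assigned to each $V$.

(4) Since $P_0$ is $ak$-independent, it is cut out by polynomials of degree at most $ak+1$. Fix $Z$, and take generic polynomials $g_1,\dots,g_{j+1}$ of degree at most $ak+1$ vanishing on $P_0$.

Remove from $Z$ the fibres over those $x\in P_0$ for which $f(x,\cdot)$ vanishes on $S$. Every other fibre over $P_0$ has dimension at most $\dim S-1$, so has codimension at least $j+1$ in $Z$. Hence the $g_i$ intersect properly on the remaining open set.

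We have $g_i^\mu\in R^{a+1}$. By (V1), the edges of $\Gamma_4$ over $P_0$ assigned to $Z$ lie on varieties of total volume $O(\mu^{-j-1}\operatorname{vol}Z)$. By (3.3) and (V2), the restrictions of $R^a$ to all the edges of $\Gamma_4$ over $P_0$ form a space of dimension $O(\beta/\mu)$. Since $P_0$ is $ak$-independent, this dimension is at least $\sum_{x\in P_0}h(\Gamma_4^x,e)$. ∎

### 3.3. Choosing the scales

Put $I=|\Gamma_0|$ and, for a small constant $c$,
$$T=mn/I,\qquad k_0=c(I/n)^{1/(a-1)},\qquad e_0=c(I/m)^{1/(b-1)}.$$
Suppose $I$ exceeds the bound of Theorem 1 by a sufficiently large factor. Then $k_0$, $e_0$, $k_0e_0/T$ and $p/T$ are all as large as we please.

For $w=(x,y)\in\Gamma_0$, let $k(w)$ be the least power of two $k$ for which $x$ is isolated in $\operatorname{cl}_k((\Gamma_0)_y)$. Define $e(w)$ symmetrically.

Each $(\Gamma_0)_y$ lies on a hypersurface of bounded degree. By (T1), the edges with $k(w)\le k_0$ number $O(nk_0^{a-1})$, which is at most $I/8$.

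If $k(w)=2k$, then $x$ is not isolated in $\operatorname{cl}_kP$. For each $x$, choose positive-dimensional components $C_k(x)\ni x$ of $\operatorname{cl}_kP$, nested as $k$ varies. By nesting, fewer than $s$ edges at $x$ are rare for some $k$. By Lemma 3.1, (T1) and (T2), only $O(mn/k)$ other edges have $k(w)=2k$. Summing over $k$, all but $I/8$ edges have $k(w)\lesssim T$.

The same statements hold for $e(w)$. So at least half of the edges satisfy $k_0<k(w)\lesssim T$ and $e_0<e(w)\lesssim T$.

Put $\theta=(a+1)(b+1)+1$ and $\eta=1/(6\theta)$. Summing a geometric series, we find $k_1,e_1$ in these ranges such that $\Gamma=\{w:k(w)=k_1,\ e(w)=e_1\}$ satisfies
$$|\Gamma|\gtrsim\omega^{-\eta}I,\qquad\text{where }\ \omega=\frac{k_1e_1}{k_0e_0}.\tag{3.4}$$
Since $k_1,e_1\le k_0e_0$, we have $1\le\omega\le\min(k_1,e_1)$.

Let $\lambda$ be a power of two with $C_1\omega^\eta\le\lambda<2C_1\omega^\eta$, where $C_1$ is a large constant. As $k_0$, $e_0$ and $k_0e_0/T$ are large in terms of $C_1$,
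$$\lambda^{3\theta}\le\min(k_1,\ e_1,\ k_1e_1/T).$$
Set $k=k_1/\lambda$, $e=e_1/\lambda^{a+1}$ and $\mu=e/\lambda^\theta$. Then $\mu\ge\lambda^\theta$ and $k\mu\ge\lambda^\theta T$. Also $\mu\lesssim T$, so Proposition 3.2 applies to $\Gamma$.

By (T2),
$$\alpha_k(\Gamma)\lesssim I/\lambda,\qquad\beta_e(\Gamma)\lesssim I/\lambda^{a+1}.$$
In particular, $\Gamma$ has $O(I/\lambda)$ endpoints. Each use of Lemma 3.1 below therefore discards $O(I/\lambda)$ rare edges. By (T1), every $\Gamma'\subset\Gamma$ satisfies
$$|\Gamma'|\lesssim\lambda^a\alpha_k(\Gamma'),\qquad|\Gamma'|\lesssim\lambda^{(a+1)b}\beta_e(\Gamma').\tag{3.5}$$

It follows at once that $|\Gamma_2|+|\Gamma_3|\lesssim I/\lambda$. By Lemma 3.1 with the sides exchanged, and since $m\le p$,
$$|\Gamma_1|\lesssim\frac I\lambda+\lambda^{(a+1)b}\,\frac me\cdot\frac{I\mu}p\lesssim\frac I\lambda.$$

Finally, let $P'$ be the set of points with at least $I/(\lambda m)$ edges in $\Gamma_4$. The other points carry at most $I/\lambda$ such edges. By part (4) of the proposition and (3.5), an $ak$-independent set carries $O(\lambda^{(a+1)b}I/\mu)$ edges of $\Gamma_4$. This has two consequences. First, the isolated points of $\operatorname{cl}_kP'$ carry $O(I/\lambda)$ edges. Second, taking a maximal $k$-independent subset of $P'$ gives
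$$h(P',k)\lesssim\lambda^{(a+1)b+1}m/\mu.$$
Apply Lemma 3.1 to the positive-dimensional components of $\operatorname{cl}_kP'$. With (T2) and (3.5), this yields
$$|\Gamma_4|\lesssim\frac I\lambda+\lambda^{\theta-1}\frac{mn}{k\mu}\lesssim\frac I\lambda.$$

Thus $|\Gamma|\lesssim I/\lambda$, with a constant independent of $C_1$. For large $C_1$ this contradicts (3.4), and Theorem 1 follows. ∎

## 4. Lines and planes in three dimensions

From now on all constants are absolute. Let $Q$ be a set of at most $n$ flats of dimension $j\in\{1,2\}$ in $K^3$. Write $x=(x',x'')\in K^j\times K^{3-j}$. After a generic projective transformation, each flat is a graph $x''=Ax'+B$, and the *slopes* $A\in K^2$ are distinct. We identify the flat with $y=(A,B)$.

We work in $K^5$ with coordinates $(x,A)$ and use $R=R(d,e)$. This space also has *product coordinates* $(x',y)$. The *lift* of $y$ is $K^j\times\{y\}$, and its volume is $d^j$.

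Let $D_i=\partial/\partial x_i'$ in product coordinates. It does not raise the degree in $x$, and it raises the degree in $A$ by at most one. An element of $R^t$ has degree at most $td$ in $x'$ in product coordinates. We assume $d\le cp$ for a small constant $c$. Every degree in $x$ or $x'$ below is then less than $p$, so Taylor's formula applies in these variables.

### 4.1. Sparse families

Given a finite family of $z$-dimensional varieties in $K^5$, the *density* of a variety $Z$ is the total volume of the members contained in $Z$, divided by $\operatorname{vol}Z$. The family is *$w$-sparse* if every variety of dimension greater than $z$ has density at most $w$. Here $w$ is a positive integer.

**Lemma 4.1.** *A $w$-sparse family has an ordering $Z_1,Z_2,\dots$ with the following property. For each $i$, some $5-z$ polynomials in $R^{C_0w}$ vanish on $Z_1\cup\dots\cup Z_i$ and have independent differentials at a general point of $Z_i$.*

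*Proof.* Subfamilies are $w$-sparse, so it suffices to find the last member. Let $U$ be the union of the family and $v$ its total volume. Let $J_t$ be generated by $I(U)\cap R^t$, so that $h_{J_t}(t)=h_U(t)\le\binom{t+z}zv$.

By (2.1), the components of $V(J_{t_0})$ of dimension greater than $z$ have total volume $O(v/t_0)$. Take $t_0$ to be a large multiple of $w$. Then members of total volume at least $3v/4$ are components of $V(J_{t_0})$.

If all these members had $m_Z(J_t)\ge2$, Lemma 2.1 would give
$$\tfrac32\binom{t-5t_0+z}{z}\le\binom{t+z}z.$$
This is false when $t$ is a large multiple of $t_0$. So $m_Z(J_t)=1$ for some member $Z$. Since $Z$ is generically smooth, the required polynomials exist. ∎

Put $\kappa_5=1$, $\kappa_{z-1}=20C_0\kappa_z^2$ and $\kappa=\kappa_2$. Call a variety $Z$ of dimension $z\ge3$ *saturated* for a family if, for some $t\le\kappa$:

- some $5-z$ polynomials in $R^t$ vanish on $Z$ and have generically independent differentials on it; and
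- every element of $R^{10t}$ that vanishes on the members contained in $Z$ vanishes on $Z$.

A variety saturated for a subfamily is saturated for the family.

**Lemma 4.2.** *If no variety is saturated and every surface has density at most $w$, then every variety of dimension at least $2$ has density at most $\kappa w$.*

*Proof.* Suppose not. Choose $Z$, of dimension $z\ge2$, maximizing $\kappa_z$ times its density. A maximum exists because volumes are positive integers and the family is finite. It exceeds $\kappa w$, so $z\ge3$.

By maximality, $\operatorname{vol}Z\le\kappa_z\operatorname{vol}Z'$ for every $Z'\supset Z$. Thus $\{Z\}$ is $\kappa_z$-sparse, and Lemma 4.1 gives the first condition with $t=C_0\kappa_z$.

If the second condition failed, (V1) would give a variety of dimension $z-1$ whose density is at least $1/(10t)$ times that of $Z$. This contradicts maximality. So $Z$ is saturated, contrary to hypothesis. ∎

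### 4.2. A decomposition

**Proposition 4.3.** *Let $e_0$ be a positive integer. If $j=1$, suppose that no plane contains more than $de_0/2$ lines of $Q$. Then $Q$ has a partition into $O(\log2n)$ classes $Q_e$, with $e=e_0,2e_0,4e_0,\dots$, and each flat $y$ has an exceptional subset $\Phi_y$, such that:*

*(a) $\Phi_y$ has at most two points if $j=1$, and lies in a line if $j=2$;*

*(b) the lifts of $Q_e$ have no saturated variety with respect to $R(d,e)$;*

*(c) for every $x\in K^3$,*
$$\sum_eh(Q_{e,x},e)\lesssim n/d^{3-j}+e_0^2,$$
*where $Q_{e,x}$ is the set of slopes of the flats $y\in Q_e$ through $x$ with $x\notin\Phi_y$.*

*Proof.* Let $Z$, of dimension $z$, be saturated for the lifts of a subset of $Q$ at a scale $e\ge e_0$. Let $F_l\in R^t$ be its $5-z$ equations.

Each $D_iF_l$ vanishes on the lifts in $Z$, hence on $Z$. So the $D_i$ are tangent to $Z$ and preserve its ideal. By Taylor's formula, the $F_l$ vanish on $K^j\times S$, where $S$ is the closure of the projection of $Z$ to the $y$-coordinates. Since $Z$ is a component of their zero set, $Z=K^j\times S$.

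*Claim.* There is a $\delta\in R^{2t}$, nonzero on $Z$, with the following property. If the lift of $y$ lies in $Z$ and $\delta$ does not vanish identically on it, then there is a set $\Phi_y$ as in (a) outside which the fibres of $Z\to K^3$ have local dimension $z-3$ along this lift.

Suppose first that some $(5-z)\times(5-z)$ minor $\delta$ of $\partial F/\partial A$ is nonzero on $Z$; take $\delta=1$ if $z=5$. Wherever $\delta\ne0$, the variety $Z$ is smooth and $Z\to K^3$ is a submersion. So $S$ is smooth at $y$, and the map
$$T_yS\to K^{3-j},\qquad(\dot A,\dot B)\mapsto\dot Ax'+\dot B\tag{4.1}$$
is onto for some $x'$. It is then onto outside the zero set $\Phi_y$ of a nonzero polynomial of degree at most $3-j$. Outside this set $Z\to K^3$ is a submersion, as required.

Otherwise (4.1) is not onto at the generic point. This is impossible for $j=2$, since $\dim S\ge1$. So $j=1$ and $\dim S\ge2$. The vectors $\dot Ax'+\dot B$ are then polynomial multiples of one primitive vector. Since they form a space of dimension at least two, that vector does not depend on $x'$. Hence $\dim S=2$. After possibly exchanging $x_2$ and $x_3$,
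$$\mathrm dA_2=\sigma\,\mathrm dA_1,\qquad \mathrm dB_2=\sigma\,\mathrm dB_1,$$
where $\sigma\in K(S)$ and $\mathrm dA_1,\mathrm dB_1$ form a basis of differentials. Exterior differentiation gives $\mathrm d\sigma=0$.

The derivation $\partial/\partial B_1$ of $K(Z)$ kills $x_1$, $A$ and $\sigma$, and sends $(x_2,x_3)$ to $(1,\sigma)$. Therefore all $(\partial_{x_2}+\sigma\partial_{x_3})^iF_l$ vanish on $Z$. By Taylor's formula, through a general point $(x,A)$ the variety $Z$ contains $\Pi\times\{A\}$, where $\Pi$ is the plane with directions $(1,A)$ and $(0,1,\sigma)$. Thus the slopes of $Z$ have as their closure a curve $\mathcal C$, and the geometric generic fibre of $Z\to\mathcal C$ is a union of conjugate planes.

If one of these planes is defined over $K$, then $Z=\Pi\times\mathcal C$, with $\mathcal C$ a line. Here $h_Z(1)=\binom{d+2}2(e+1)$, while each lift imposes $d+1$ conditions. Saturation then forces more than $de/2$ lines of $Q$ into $\Pi$, contrary to hypothesis.

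So the $K$-points of these planes, which are the same for all conjugates, lie on a line $\ell_0$. If $Z\to K^3$ has an infinite fibre over $x$, then $\{x\}\times\mathcal C\subset Z$, so $x\in\ell_0$. Take $\Phi_y=y\cap\ell_0$. If $\ell_0\in Q$, let $\delta$ be a linear polynomial vanishing on its lift but not on $Z$; otherwise let $\delta=1$. This proves the claim.

Call the flats in the claim *good* for $Z$. If $H\in R^{5t}$ vanishes on their lifts, then $H\delta$ vanishes on $Z$ by saturation, and so does $H$. Lemma 2.1 gives $h_Z(5t)\ge\operatorname{vol}Z$. Hence the number $n_Z$ of good flats satisfies $n_Zd^j\gtrsim\operatorname{vol}Z$.

Apply (V1) with $\mu=d$ to the three linear equations of a point $x$. The $(z-3)$-dimensional components of the fibre over $x$ have total volume at most $\operatorname{vol}Z/d^3$. So the set $T$ of slopes of good flats through $x$ with $x\notin\Phi_y$ satisfies
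$$h(T,2e)\lesssim n_Z/d^{3-j}.\tag{4.2}$$

For $e\ge n$ there is no saturated variety. Indeed, it would have constant slope, hence contain only one lift, and a lift is cut out by linear equations. Start at the first scale $2^ie_0\ge n$ and halve $e$ repeatedly down to $e_0$. At each scale, as long as the remaining flats have a saturated variety, remove its good flats.

Let $Q_{2e}$ be the set removed at scale $e$. Let $Q_{e_0}$ be the final remainder, with $\Phi_y=\emptyset$. Then (b) holds by construction. Part (c) follows from (4.2) and the trivial bound $h(Q_{e_0,x},e_0)\lesssim e_0^2$. ∎

### 4.3. A local vanishing lemma

Suppose a subset of $Q_e$ has been ordered. For an incidence $(x,y)$ with $x\notin\Phi_y$, let $\varepsilon(x,y)$ be the least degree of a polynomial in $A$ that is nonzero at the slope of $y$ and vanishes at all earlier slopes in $Q_{e,x}$. For fixed $x$, the slopes with $\varepsilon(x,y)\le l$ are $l$-independent, by triangularity.

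Suppose there are $m$ points and each class is split into at most two ordered subsets. By (c) and (V4), for any constant $C$, the incidences with $\varepsilon\le Ce$ number in total
$$O\big(mn/d^{3-j}+me_0^2\big).\tag{4.3}$$

**Lemma 4.4.** *Let $F_1,\dots,F_r\in R^t$, with $t=O(1)$, vanish on the lifts of $y$ and all earlier flats. Let $M(x')$ be the matrix $\partial F/\partial y$ at $(x',y)$ in product coordinates. If $\varepsilon=\varepsilon(x_0,y)>4te$, there is a nonzero vector $u=(\dot A,-\dot Ax_0')$ such that $M(x')u$ vanishes to order at least $\varepsilon/4$ at $x_0'$.*

*Proof.* The polynomials $A\mapsto D^\gamma F_i(x_0,A)$, with $|\gamma|<\varepsilon/4$, have degree less than $\varepsilon/2$. They vanish at the slope $A^0$ of $y$ and at all earlier slopes in $Q_{e,x_0}$.

Suppose two of them, $G_1$ and $G_2$, have independent differentials at $A^0$. Write $G_i=\sum_la_{il}(A)(A_l-A^0_l)$ with $\deg a_{il}<\varepsilon/2$. Then $\det(a_{il})$ is nonzero at $A^0$ and vanishes at every other common zero. This contradicts the definition of $\varepsilon$.

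So all their differentials at $A^0$ annihilate some $\dot A\ne0$. In product coordinates, this says that $\partial^\gamma M(x_0')u=0$ for $|\gamma|<\varepsilon/4$. ∎

## 5. Proof of Theorem 3

We may assume $p$ is large. Apply Proposition 4.3 with $j=1$ and $e_0=\lceil2\sqrt n/d\rceil$, and fix a class $Q_e$.

We first split $Q_e$ into two ordered subsets with the following property. For every line, three polynomials in $R^{O(1)}$ vanish on its lift and on all earlier lifts, and their matrix $M$ has generic rank three.

Let $w$ be a large constant, and let $\mathcal S$ be the family of surfaces in $K^5$ in which the lifts of $Q_e$ have density greater than $w$. By (V1), an element of $R^{10\kappa}$ vanishing on the lifts in such a surface vanishes on the surface. So a variety saturated for a finite subfamily of $\mathcal S$ would be saturated for $Q_e$.

By Lemma 4.2, every finite subfamily of $\mathcal S$ is therefore $\kappa$-sparse. Its total volume is at most $\kappa\operatorname{vol}K^5$, so $\mathcal S$ is finite. Order it as $S_1,S_2,\dots$ by Lemma 4.1. Let $\delta_i\in R^{3C_0\kappa}$ be a Jacobian minor of the three resulting polynomials that is nonzero on $S_i$.

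The first subset consists of the lines whose lift lies in some $S_i$ but not in $\{\delta_i=0\}$, ordered by the least such $i$. For the remaining lines, every surface has density at most $w$, by (V1). They are $\kappa w$-sparse by Lemma 4.2, and Lemma 4.1 orders them. This gives the required splitting.

Fix a line $y$ and its $3\times4$ matrix $M(x')$, whose entries have degree $O(d)$. There are two cases.

- Some row of the derivative $M'$ is outside the row space of $M$ over $K(x')$. Adjoin the corresponding polynomial $D_1F_i$. We obtain a nonsingular $4\times4$ matrix.
- No such row exists. Let $\tau(x')$ span the kernel of $M$, normalized to have one coordinate equal to $1$. Then $M\tau'=-M'\tau=0$, so $\tau'=0$. The entries of $\tau$ are rational functions of degree less than $p$, so $\tau$ is constant. Thus $M$ induces a nonsingular $3\times3$ matrix on $K^4/K\tau$.

In both cases we have a nonzero determinant of degree $O(d)$. By Lemma 4.4, it vanishes to order at least $e$ at each nonexceptional point of $y$ with $\varepsilon>Ce$. The only possible failure is in the second case when $u\in K\tau$, which happens for at most one point of $y$. So $y$ has $O(d/e+1)$ such incidences.

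Adding (4.3) and the exceptional incidences, the total is
$$O\big(nd/e_0+n+mn/d^2+me_0^2\big)=O\big(n^{1/2}d^2+mn/d^2+m+n\big).$$
Take $d\asymp\min(m^{1/4}n^{1/8},cp)$. ∎

## 6. Proof of Theorem 2

We may assume $p$ is large.

**The plane.** Write $q(z)=z_1z_2$. In the split case the points lie in $\mathbb F_p^2$. In the anisotropic case they are the pairs $(z,z^p)$ with $z\in\mathbb F_{p^2}$.

Let $E$ have $N\ge4p$ points. Let $h_i$ be the largest number of its points with a common $i$th coordinate. We show that
$$h_1h_2\le2N\quad\Longrightarrow\quad|q(E-E)|\gtrsim\min(p,N/\log N).\tag{6.1}$$

For $a,b\in E$, consider the $N^2$ distinct lines
$$\ell_{a,b}=\{(u,\ b_2-ua_1,\ a_2-ub_1):u\in K\}.$$
The plane $c_1x_1+c_2x_2+c_3x_3=c_0$ contains $\ell_{a,b}$ exactly when
$$c_2a_1+c_3b_1=c_1,\qquad c_2b_2+c_3a_2=c_0.$$
It therefore contains at most $N$ of the lines if $c_2c_3\ne0$, and at most $h_1h_2$ otherwise.

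A point with $u\ne0$ lies on at most $N$ of the lines. Apply Theorem 3 with $n=4N^2$. For $r\ge r_0:=CN^2/p^2$, the number of such points on at least $r$ lines is $O(N^3/r^2)$.

If $q(a-a')=q(b-b')\ne0$, then $\ell_{a,b}$ and $\ell_{a',b'}$ meet at $u=(b_2-b_2')/(a_1-a_1')$. This value lies in $\mathbb F_p^*$ in the split case and satisfies $u^{p+1}=1$ in the anisotropic case. So each line has at most $p+1$ relevant points. Separate the points on fewer than $r_0$ lines, and sum dyadically over the rest. The number of quadruples with $q(a-a')=q(b-b')\ne0$ is
$$O(r_0N^2p+N^3\log N)=O(N^4/p+N^3\log N).$$
At least $N^2-2pN\ge N^2/2$ ordered pairs have nonzero distance. Cauchy–Schwarz now gives (6.1).

In the anisotropic case $h_1=h_2=1$. In the split case, keep only the fibres of the first coordinate whose sizes lie in a suitable interval $[h,2h)$. This leaves $N'\gtrsim N/\log p$ points, with $h_1<2h$ and $h_2\le N'/h$. Thus a planar set determines $\Omega(p)$ distances if it has $\Omega(p\log p)$ points in the anisotropic case, or $\Omega(p\log^2p)$ points in the split case.

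**Higher dimensions.** We use the extraction idea of Pham, Shen and Xue (see [PSTX]) and include the proof. Let $\nu\ge2$.

By the evaluation of Gauss sums, every nontrivial character sum over the cone $\{q=0\}$ has modulus at most $p^\nu$. So $O(|E|^2/p+p^\nu|E|)$ pairs in $E$ have distance zero.

Choose a uniformly random totally isotropic subspace $U$ of dimension $\nu-1$. There are $\asymp p^{2\nu-1}$ nonzero isotropic vectors. By Witt's theorem, each lies in $U$ with probability $O(p^{-\nu})$. Hence, for some $U$, only $O(|E|+|E|^2/p^{\nu+1})$ pairs have difference in $U$. On the other hand, at least $|E|^2/p^{\nu-1}$ pairs have difference in $U^\perp$.

By Cauchy–Schwarz, the points of $E$ in some coset of $U^\perp$ occupy
$$\Omega\big(\min(|E|/p^{\nu-1},\,p^2)\big)$$
cosets of $U$. After a translation, these cosets form a subset of the nondegenerate quadratic plane $U^\perp/U$, and all its distances occur in $E$. This plane is anisotropic when $q$ has Witt index $\nu-1$. The planar result completes the proof. ∎

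## 7. Proof of Theorem 4

We may assume that $p$ is large and $s\le m$. The relation $x_3-B=A\cdot x'$ is symmetric in points and planes. Apply Proposition 4.3 with $j=2$ to the planes, taking $e_0=\lceil(n/d)^{1/2}\rceil$. Apply it dually to the points, with $\lceil(m/d)^{1/2}\rceil$ in place of $e_0$. Put $\Lambda=\log2n$.

**Exceptional incidences.** At most $sn$ incidences have $x\in\Phi_y$. In a dual exceptional incidence, the plane contains a specified line $\ell_x$ through $x$. Each line is specified by at most $s$ points.

Split the points into $s$ groups of size $O(m/s)$, with distinct lines $\ell_x$ in each group. Intersect with a generic plane and apply (1.1) to each group. These incidences number
$$O\big(s^{1/3}(mn)^{2/3}+sn+mn/p\big).$$
This is acceptable, because $s^{1/3}(mn)^{2/3}\le sn+mn^{1/2}\le sn+(mn)^{3/4}$.

**Other incidences.** By Lemma 4.2, each class is $\kappa$-sparse. Order it by Lemma 4.1. This defines $\varepsilon(x,y)$, and dually $\varepsilon^*(x,y)$. For each plane $y$ it also gives a nonzero polynomial $\delta_y=\det M$ on $y$, of degree $O(d)$.

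Discard the $O(mn/d+n)$ incidences counted by (4.3) and its dual. For the rest, $\varepsilon>Ce_0$ and $\varepsilon^*\ge1$. By Lemma 4.4, $\delta_y$ has multiplicity at least $\varepsilon/4$ at $x$.

Put $\rho=(m/n)^{1/2}$. We count the remaining incidences on a fixed plane $y$ with $\varepsilon^*\le\rho\varepsilon$. For each of them, let $\mu$ be the largest power of two not exceeding $\varepsilon/8$. The derivatives of $\delta_y$ of order at most $\mu$ vanish to order at least $\mu$ at $x$.

By (2.1), at most $O(d^2/\mu^2)$ such points $x$ are isolated common zeros of these derivatives. The sum over $\mu$ is $O(d^2/e_0^2)=O(d^3/n)$.

Every other $x$ lies on an irreducible curve $\mathcal C$ along which $\delta_y$ has multiplicity $m_{\mathcal C}\gtrsim\varepsilon$. Then $1\le\varepsilon^*\lesssim\rho m_{\mathcal C}$. Within one dual class, such points on $\mathcal C$ are $O(\rho m_{\mathcal C})$-independent, so there are $O(\rho m_{\mathcal C}\deg\mathcal C)$ of them. There are $O(\Lambda)$ dual classes, and $\sum m_{\mathcal C}\deg\mathcal C\lesssim d$.

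Summing over planes, the incidences with $\varepsilon^*\le\rho\varepsilon$ number $O(d^3+\Lambda d\sqrt{mn})$. By duality, the same bound holds for those with $\varepsilon<\varepsilon^*/\rho$. So the nonexceptional incidences number
$$O\big(mn/d+n+d^3+\Lambda d\sqrt{mn}\big).$$
Take $d\asymp\min\big((mn)^{1/4}\Lambda^{-1/2},cp\big)$. ∎

## References

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay Rings*, Cambridge University Press, 1993.

[Ch] M. Chardin, Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique, *Bull. Soc. Math. France* 117 (1989).

[CP] M. Chardin, P. Philippon, Régularité et interpolation, *J. Algebraic Geom.* 8 (1999).

[dZ] F. de Zeeuw, A short proof of Rudnev's point-plane incidence bound, arXiv, 2016.

[ES] G. Elekes, M. Sharir, Incidences in three dimensions and distinct distances in the plane, *Combin. Probab. Comput.* 20 (2011).

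[ET] G. Elekes, C. D. Tóth, Incidences of not-too-degenerate hyperplanes, *Proc. SoCG* (2005).

[Fa] G. Faltings, Diophantine approximation on abelian varieties, *Ann. of Math.* 133 (1991).

[FPSSZ] J. Fox, J. Pach, A. Sheffer, A. Suk, J. Zahl, A semi-alg&#8203;ebraic version of Zarankiewicz's problem, *J. Eur. Math. Soc.* 19 (2017).

[GK] L. Guth, N. H. Katz, On the Erdős distinct distances problem in the plane, *Ann. of Math.* 181 (2015).

[IR] A. Iosevich, M. Rudnev, Erdős distance problem in vector spaces over finite fields, *Trans. Amer. Math. Soc.* 359 (2007).

[Le] M. Lewko, A Szemerédi–Trotter theorem in arbitrary fields, arXiv:2609.27023.

[LQ] Le Quang-Ham, A planar algebraic Zarankiewicz theorem over prime fields, arXiv:2609.33327.

[MPPRS] B. Murphy, G. Petridis, T. Pham, M. Rudnev, S. Stevens, On the pinned distances problem in positive characteristic, *J. London Math. Soc.* 105 (2022).

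[MST] A. Milojević, B. Sudakov, I. Tomon, Point-variety incidences, unit distances and Zarankiewicz's problem for algebraic graphs, arXiv, 2024.

[MX] Miao, Xie, The Szemerédi–Trotter estimate in finite field with its applications, arXiv:2609.35190.

[NW] Z. Nie, A. Y. Wang, Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry, *J. Combin. Theory Ser. A* 134 (2015).

[Ph] P. Philippon, Lemmes de zéros dans les groupes algébriques commutatifs, *Bull. Soc. Math. France* 114 (1986).

[PSTX] T. Pham, C.-Y. Shen, D. T. Tran, B. Xue, Quadratic distances in even dimensions over prime fields, arXiv:2610.01795.

[Ru] M. Rudnev, On the number of incidences between points and planes in three dimensions, *Combinatorica* 38 (2018).

[SS] G. Scheja, U. Storch, Über Spurfunktionen bei vollständigen Durchschnitten, *J. Reine Angew. Math.* 278/279 (1975).

[TY] J. Tidor, H.-H. H. Yu, Multilevel polynomial partitioning and semialgebraic hypergraphs: regularity, Turán, and Zarankiewicz results, arXiv, 2024.

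[Wa] M. N. Walsh, The polynomial method over varieties, *Invent. Math.* 222 (2020).
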